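# Hölder continuity of the density of states for Bloch electrons at irrational magnetic flux

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two-dimensional Schrödinger operators with a bounded periodic electric potential and a periodic magnetic field of irrational flux. Suppose that the partial quotients of the flux have bounded averages, as they do for badly approximable numbers. We prove that the density of states is the sum of a locally finite family of atoms and a locally Hölder continuous measure. It follows that the spectrum has positive Hausdorff dimension near each of its non-isolated points, and that every state with a continuous spectral component spreads at least like a power of time. For every Brjuno flux we obtain an explicit modulus of continuity. The potentials need not be small or smooth.

## 1 Introduction

An electron moving in a planar crystal under a perpendicular magnetic field has a spectrum that depends sharply on the magnetic flux $\theta$ through one cell. For rational $\theta$, Bloch theory applies and the spectrum consists of bands, some of which may be flat [Gr2]. For irrational $\theta$ one expects a hierarchy of ever narrower sub-bands, as in the Hofstadter butterfly. This paper determines a limit on how strongly the states can concentrate in that hierarchy. We work with the continuum Hamiltonian itself.

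### 1.1 Informal overview

Most rigorous information at irrational flux concerns lattice models.

The integrated density of states of an ergodic discrete Schrödinger operator is log-Hölder continuous [CS]. For analytic quasi-periodic potentials and Diophantine frequencies, Hölder continuity holds when the Lyapunov exponent is positive [GS] and at small coupling [AJ]. Long-range hopping with large potentials is treated in [GYZ, LWYZ]. Some arithmetic condition is needed, since for Liouville frequencies the log-Hölder bound is optimal already for the almost Mathieu operator [ALSZ]. For the critical almost Mathieu operator, the spectrum has positive Hausdorff dimension for a class of frequencies with large partial quotients [HLQZ], and for almost every frequency [QW].

The continuum operator can be reduced to effective lattice Hamiltonians in several asymptotic regimes [HS, Be, Ne]. In some of these regimes its spectrum has been analysed at irrational flux [HS, DSS]. For a general periodic potential, several questions remained.

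- Does the density of states have any modulus of continuity away from its jumps? The log-Hölder estimate of Bourgain and Klein [BK] concerns operators without magnetic field.
- Can the jumps accumulate? They do occur for non-constant potentials, as Danilov has shown [Da]. His examples depend on one variable, so they are periodic for lattices of any flux.
- Does the spectrum have positive dimension, and do wave packets spread at a power rate?

We answer these questions for every flux whose partial quotients have bounded averages. We answer the first two for every Brjuno flux. To our knowledge, none of these statements was known for general periodic potentials.

The proof uses neither transfer matrices nor an effective Hamiltonian. We add a constant imaginary vector potential $iy$, as Thomas did for periodic operators [Th], and study a regularized determinant per unit cell. This determinant is log-convex in $y$. Such convexity is the basis of the work of Herman [He] and Avila [Av] on Lyapunov exponents, and it is related to Brown's subharmonicity theorem for the Fuglede–Kadison determinant [Br]. We combine it with an uncertainty principle, as follows.

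- Suppose that a small density $\mu$ of states stays concentrated near an energy over $\ell$ logarithmic scales. By convexity, these approximate zero modes persist for $|y|\lesssim \ell\mu$.
- The Laplacian in $y$ of the log-determinant bounds the spatial spread of these modes.
- The magnetic translations do not commute. This forces the spread to be at least of order $q$, where $q$ is the largest denominator of $\theta$ below about $1/\mu$.

A convex function of bounded slope has limited total curvature on a disc. Hence $\ell\mu q\lesssim1$, and iterating this inequality gives the theorem.

### 1.2 The basic framework

Let $\Gamma=\mathbb Ze_1+\mathbb Ze_2\subset\mathbb R^2$ be a lattice with unit cell $\Omega$, oriented so that $e_1\wedge e_2=|\Omega|$. We write $\chi_D$ for multiplication by the indicator of a set $D$, and $B_\rho$ for the closed disc of radius $\rho$ centred at $0$. Scalar products are antilinear in the first variable.

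Fix $b\in\mathbb R$ and put $\theta=b|\Omega|/2\pi$. The magnetic translations
$$(T_\gamma f)(x)=e^{\frac{ib}{2}\gamma\wedge x}f(x-\gamma),\qquad\gamma\in\Gamma,$$
are unitary on $L^2(\mathbb R^2)$. The generators $T_i:=T_{e_i}$ satisfy $T_1T_2=e^{2\pi i\theta}T_2T_1$.

### 1.3 Covariant operators

Let $\mathcal M$ be the von Neumann algebra of bounded operators that commute with all $T_\gamma$. It carries the faithful, normal, semifinite trace $\tau(S)=\operatorname{Tr}(\chi_\Omega S\chi_\Omega)$; see [Gr1] and Appendix A. We put $\|S\|_2^2=\tau(S^*S)$.

If $\|S\|_2<\infty$, then $S$ has a locally square integrable kernel with $|S(x+\gamma,x'+\gamma)|=|S(x,x')|$. We define its *spread* by
$$\mathcal E(S)=\int_\Omega dx'\int_{\mathbb R^2}dx\,|x-x'|^2\,|S(x,x')|^2\in[0,\infty].$$
The quantity $\mathcal E^{1/2}$ satisfies the triangle inequality. By Fatou's lemma it is lower semicontinuous for $\|\cdot\|_2$. Summing over an orthonormal basis $\{v\}$ of $\mathbb R^2$, we have
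$$\mathcal E(S)=\sum_v\lim_{t\to0}t^{-2}\big\|e^{-itv\cdot x}Se^{itv\cdot x}-S\big\|_2^2 .\tag{1.1}$$
In particular $\mathcal E(S^2)\le4\|S\|^2\mathcal E(S)$.

## 2 The problem

### 2.1 The Hamiltonian

**Hypothesis 2.1.** The vector potential is $A(x)=\frac b2(-x_2,x_1)+A_{\rm per}(x)$. The functions $A_{\rm per}:\mathbb R^2\to\mathbb R^2$ and $V:\mathbb R^2\to\mathbb R$ are bounded, measurable and $\Gamma$-periodic.

Every bounded periodic magnetic field of mean $b$ has a vector potential of this form. Put $\Pi=-i\nabla-A$, and let
$$H=\Pi^2+V$$
be the self-adjoint operator defined by its quadratic form. We shift the energy so that $V\ge1$. Then $H\ge1$ and $\|\Pi f\|^2\le\langle f,Hf\rangle$.

The operator $H$ commutes with the magnetic translations. Its *density of states* is the measure $\nu(I)=\tau(\mathbf 1_I(H))$. Since $\tau$ is faithful, the support of $\nu$ is $\sigma(H)$ and its atoms are the eigenvalues of $H$. We denote by $\nu_c$ the continuous part of $\nu$.

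The diamagnetic inequality [Si] gives $\tau(e^{-tH})\le|\Omega|/(4\pi t)$. Therefore
$$\tau\big((H+\lambda)^{-2}\big)\le\frac{|\Omega|}{4\pi\lambda}\quad(\lambda>0),\qquad\tau(H^{-2})<\infty.\tag{2.1}$$

### 2.2 The arithmetic hypothesis

Let $\theta$ be irrational, with partial quotients $a_1,a_2,\dots$ and denominators $1=q_0\le q_1<q_2<\cdots$. For $x\ge1$ let $q(x)$ be the largest $q_k$ not exceeding $x$.

**Hypothesis 2.2.** The flux is a Brjuno number, that is, $\sum_k q_k^{-1}\log q_{k+1}<\infty$.

At most $1+\log_2q_{k+1}$ integers $j\ge 0$ satisfy $q(2^j)=q_k$. Hence Hypothesis 2.2 implies
$$\sum_{j\ge0}\frac1{q(2^j)}<\infty.\tag{2.2}$$
The modulus of continuity will be expressed through
$$\Lambda(j)=\sum_{i=0}^j\frac{2^i}{q(2^i)}.$$

### 2.3 The main result

**Theorem 2.3.** *Assume Hypotheses 2.1 and 2.2, and let $J\subset\mathbb R$ be a compact interval.*

1. *There is $\delta>0$, depending only on $\Gamma,\theta,J$, such that $\nu(\{E\})\ge\delta$ for every eigenvalue $E\in J$. In particular $J$ contains finitely many eigenvalues.*
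2. *There is $C>0$ such that, for all $E\in J$ and all integers $j\ge0$,*
$$\nu_c([E-\varepsilon,E+\varepsilon])\le2^{-j}\qquad\text{whenever }0<\varepsilon\le e^{-C\Lambda(j)}.\tag{2.3}$$

The estimate is uniform on $J$, including neighbourhoods of embedded eigenvalues. The first point is proved in Section 5 and the second in Section 6.

### 2.4 Some particular cases

**Corollary 2.4.** *Assume Hypothesis 2.1 and let $J$ be a compact interval. The following bounds hold for all sufficiently short intervals $I\subset J$.*

1. *If $\sup_k(a_1+\dots+a_k)/k<\infty$, there is $\gamma>0$ such that $\nu_c(I)\le|I|^\gamma$.*
2. *For almost every $\theta$ and every $\kappa>0$,*
$$\nu_c(I)\le\exp\Big(-\frac{\log(1/|I|)}{(\log\log(1/|I|))^{1+\kappa}}\Big).$$
3. *If $q_{k+1}=O(q_k^\beta)$ with $\beta>1$, then $\nu_c(I)\le C(\log(1/|I|))^{-\beta/(\beta-1)}$.*

*Proof.* Hypothesis 2.2 holds in all three cases. The terms of $\Lambda(j)$ with $q(2^i)=q_l$ add up to at most $2q_{l+1}/q_l\le4a_{l+1}$. Since $q_{2j+2}>2^j$, we get
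$$\Lambda(j)\le4(a_1+\dots+a_{2j+2}).$$
In the first case this gives $\Lambda(j)=O(j)$.

For almost every $\theta$ we have $a_1+\dots+a_k=O(k\log^{1+\kappa/2}k)$, by [DV] and the Borel–Bernstein theorem. So $\Lambda(j)=O(j\log^{1+\kappa/2}j)$ in the second case.

In the third case $q(x)\ge cx^{1/\beta}$, so $\Lambda(j)=O(2^{j(1-1/\beta)})$. In each case we apply (2.3) with the largest admissible $j$. ∎

**Corollary 2.5.** *Assume Hypothesis 2.1 and $\sup_k(a_1+\dots+a_k)/k<\infty$.*

1. *If $E$ is a non-isolated point of $\sigma(H)$, then $\sigma(H)\cap U$ has positive Hausdorff dimension for every neighbourhood $U$ of $E$.*
2. *If $\psi$ is not in the closed span of the eigenfunctions of $H$, there is $\gamma>0$ with the following property. For every $p>0$ there is $c>0$ such that*
$$\frac1T\int_0^T\big\||x|^{p/2}e^{-itH}\psi\big\|^2dt\ge c\,T^{p\gamma/2}\qquad(T\ge1).$$

This corollary is proved in Section 7. There we also show that every small non-constant trigonometric potential gives the lowest Landau band positive dimension.

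**Remark 2.6.** We do not treat non-Brjuno fluxes, and we do not claim that (2.3) is optimal for the continuum operator. The fluxes in Corollary 2.5 include all quadratic irrationals but form a null set. Positivity of the dimension for almost every flux does not follow from our estimates.

From now on Hypotheses 2.1 and 2.2 are assumed. Unless stated otherwise, constants depend only on $\Gamma$, $\theta$ and $J$.

## 3 The uncertainty principle for covariant operators

Sobolev inequalities on the noncommutative torus hold for all $\theta$ with the commutative exponents [XXY]. We need versions that gain a factor $q$. In this section $q$ denotes any of the denominators $q_k$.

### 3.1 A large sieve estimate

**Lemma 3.1.** *For all $\phi,\psi\in L^2(\mathbb R^2)$,*
$$\sum_{0\le m,n<q}|\langle\phi,T_1^mT_2^n\psi\rangle|^2\le Cq\,\|\phi\|^2\|\psi\|^2.$$

*Proof.* Divide $\mathbb R/\mathbb Z$ into $q$ half-open arcs $I_l$ of length $1/q$. Let $\omega$ be a complex measure on $\mathbb R/\mathbb Z$. The Fejér kernel of order $2q$ is bounded by $Cq(1+q^2\operatorname{dist}(\cdot,\mathbb Z)^2)^{-1}$, so the Schur test gives
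$$\sum_{0\le m<q}|\hat\omega(m)|^2\le2\sum_m\Big(1-\frac{|m|}{2q}\Big)_+|\hat\omega(m)|^2\le Cq\sum_l|\omega|(I_l)^2.\tag{3.1}$$

Let $\mathsf E$ be the spectral measure of $T_1$, viewed on $\mathbb R/\mathbb Z$. The commutation relation gives $T_2^{-n}\mathsf E(I)T_2^n=\mathsf E(I-n\theta)$. For $\omega_n=\langle\phi,\mathsf E(\cdot)T_2^n\psi\rangle$ we therefore have
$$|\omega_n|(I_l)\le\|\mathsf E(I_l)\phi\|\,\|\mathsf E(I_l-n\theta)\psi\|.$$
The points $n\theta$, $0\le n<q$, are $1/(2q)$-separated modulo $1$. For fixed $l$, the arcs $I_l-n\theta$ thus cover each point at most three times. Apply (3.1) to each $\omega_n$, sum over $n$, and then sum over $l$. ∎

**Lemma 3.2.** *Let $S\in\mathcal M$ be non-negative, and let $D$ be a disc of radius $r\ge q$. Then*
$$\|\chi_DS\chi_D\|\le C\,\frac{r^2}{q}\,\tau(S).$$

*Proof.* Let $\psi$ be a unit vector supported in $D$, and put $\psi_{mn}=T_1^mT_2^n\psi$ for $0\le m,n<q$. These vectors are supported in a union $D'$ of at most $Cr^2$ cells. By Lemma 3.1, $\sum|\psi_{mn}\rangle\langle\psi_{mn}|\le Cq\chi_{D'}$. Since $S$ commutes with the magnetic translations,
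$$q^2\langle\psi,S\psi\rangle=\sum_{m,n}\langle\psi_{mn},S\psi_{mn}\rangle\le Cq\operatorname{Tr}(\chi_{D'}S\chi_{D'})\le Cqr^2\tau(S).\qquad∎$$

### 3.2 Nash and Sobolev inequalities

**Proposition 3.3.** *There is $C_0$ such that, for every non-negative $S\in\mathcal M$ of finite trace and every $r\ge q$,*
$$\|S\|_2^2\le C_0\frac{r^2}{q}\,\tau(S)^2+\frac{\mathcal E(S)}{r^2}.\tag{3.2}$$

*Proof.* Choose a disc $D$ of radius $Cr$ that contains the $r$-neighbourhood of a union of at least $r^2$ cells. Keeping only the part $|x-x'|\le r$ of the kernel, we obtain
$$\|\chi_DS\chi_D\|_{\rm HS}^2\ge r^2\big(\|S\|_2^2-r^{-2}\mathcal E(S)\big).$$
By Lemma 3.2, the left side is at most
$$\|\chi_DS\chi_D\|\operatorname{Tr}(\chi_DS\chi_D)\le Cr^4\tau(S)^2/q.\qquad∎$$

**Lemma 3.4.** *For every $\epsilon>0$ there is $C_\epsilon$ such that, for all $S\in\mathcal M$ with $\|S\|_2<\infty$,*
$$\|S\|\le C_\epsilon\|S\|_2+\epsilon\,\mathcal E(S)^{1/2}.$$

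*Proof.* For $j\ge1$, let $S_j$ be obtained by restricting the kernel of $S$ to $2^{j-1}<|x-x'|\le2^j$. For $S_0$ we restrict it to $|x-x'|\le1$. Each $S_j$ belongs to $\mathcal M$.

Decomposing the plane into squares of side $2^j$ shows that $\|S_j\|\le C\sup_D\|S_j\chi_D\|$, where $D$ ranges over discs of radius $2^j$. Lemma 3.2, applied to $S_j^*S_j$, then gives
$$\|S_j\|^2\le C4^j\|S_j\|_2^2/q(2^j).$$
For $j\ge1$ the right side is at most $C\mathcal E(S_j)/q(2^j)$. Since $\sum_j\mathcal E(S_j)=\mathcal E(S)$, we obtain for every integer $R\ge0$
$$\|S\|\le C2^R\|S\|_2+C\Big(\sum_{j>R}\frac1{q(2^j)}\Big)^{1/2}\mathcal E(S)^{1/2}.$$
The lemma follows from (2.2). ∎

We shall also use the following form of gap labelling, proved in Appendix A. For $K>0$ put
$$\mathcal D_K=\{p+n\theta:\ p,n\in\mathbb Z,\ |n|\le K\}.$$
This set has no accumulation point.

**Lemma 3.5.** *Let $F\in\mathcal M$ be self-adjoint, with spectrum in $[0,\frac14]\cup[\frac34,1]$, and suppose that $\|F\|_2^2+\mathcal E(F)\le K$. Then $\tau(\mathbf 1_{[1/2,1]}(F))\in\mathcal D_{CK}$.*

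## 4 The imaginary vector potential

### 4.1 Counting approximate zero modes

Fix $E\in J$. For $w\in\mathbb C^2$ define
$$X(w)=H-E+2w\cdot\Pi+w\cdot w\quad\text{on }D(H).$$
The perturbation is $H$-bounded with relative bound zero. Hence $X(w)$ is closed and $X(w)^*=X(\bar w)$. Moreover,
$$X(w+k)=e^{-ik\cdot x}X(w)e^{ik\cdot x}\qquad(k\in\mathbb R^2).\tag{4.1}$$
For $s\in\mathbb R$ and $y\in\mathbb R^2$ put
$$F_s(w)=e^{2s}\big(X(w)^*X(w)+e^{2s}\big)^{-1}\in\mathcal M,\qquad N(s,y)=\tau\big(F_s(iy)\big).$$
Thus $N(s,y)$ is a smoothed count of the singular values of $X(iy)$ below $e^s$. It is non-decreasing in $s$. At $y=0$,
$$N(s,0)=\int\phi_s(\lambda-E)\,d\nu(\lambda),\qquad\phi_s(x):=\frac{e^{2s}}{x^2+e^{2s}}.\tag{4.2}$$

**Lemma 4.1.** *Let $L\ge1$, $|w|\le L$ and $s_L:=2\log L$. Then*
$$\|(H+L^2)f\|^2\le C\big(\|X(w)f\|^2+L^4\|f\|^2\big)\qquad(f\in D(H)),\tag{4.3}$$
*and $\tau(F_{s_L}(w))\le CL^2$.*

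*Proof.* We have $2L\|\Pi f\|\le\frac12\|Hf\|+2L^2\|f\|$. Hence $\|Hf\|\le2\|X(w)f\|+CL^2\|f\|$, which gives (4.3). This inequality between forms implies $F_{s_L}(w)\le CL^4(H+L^2)^{-2}$. We conclude by (2.1). ∎

### 4.2 The curvature identity

It is convenient to work with the bounded operators
$$Z=X(w)H^{-1},\qquad M=Z^*Z+e^{2s}H^{-2}.$$
The operator $Z$ is a polynomial in $w$ with coefficients in $\mathcal M$. For $f=H^{-1}g$ we have
$$\langle g,Mg\rangle=\|X(w)f\|^2+e^{2s}\|f\|^2.$$
So $M$ is boundedly invertible by (4.3), and $(X^*X+e^{2s})^{-1}=H^{-1}M^{-1}H^{-1}$. It follows that
$$F_s(w)=e^{2s}H^{-1}M^{-1}H^{-1},\qquad\tilde F:=1-ZM^{-1}Z^*=e^{2s}(XX^*+e^{2s})^{-1}=F_s(\bar w).\tag{4.4}$$
Since $\tau(H^{-2})<\infty$, both operators are smooth functions of $(s,w)$ in the trace norm.

Let $v\in\mathbb R^2$ be a unit vector, and let $Z'=2v\cdot(\Pi+w)H^{-1}$ be the complex derivative of $Z$ in the direction $v$. At $w=iy$ define
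$$\mathcal K_v(s,y)=\tau\big(M^{-1/2}Z'^*\tilde FZ'M^{-1/2}\big)\in[0,\infty).$$

**Lemma 4.2.** *The following statements hold.*

1. $(v\cdot\nabla_y)^2N=2\,\partial_s\mathcal K_v$.
2. $\mathcal E(F_s(iy))\le4\sum_v\mathcal K_v(s,y)$, *the sum being over an orthonormal basis.*
3. *If $L\ge1$ and $|y|\le L$, then $\mathcal K_v(s_L,y)\le C$.*

*Proof.* Put $w=iy+\zeta v$ with $\zeta\in\mathbb C$. We write $\partial,\bar\partial$ for the Wirtinger derivatives in $\zeta$.

(1) The operator $\dot M:=\partial_sM=2e^{2s}H^{-2}$ has finite trace and does not depend on $\zeta$. We have $\tau(F_s(w))=\frac12\tau(\dot MM^{-1})$. By (4.1) this function depends only on $\operatorname{Im}\zeta$, so
$$(v\cdot\nabla_y)^2N=2\,\tau(\dot M\,\partial\bar\partial M^{-1}).$$
From $\partial M=Z^*Z'$, $\bar\partial M=Z'^*Z$ and $\partial\bar\partial M=Z'^*Z'$ we obtain
$$\partial\bar\partial M^{-1}=M^{-1}\big(Z^*Z'M^{-1}Z'^*Z-Z'^*\tilde FZ'\big)M^{-1}.$$
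On the other hand $\partial_s\tilde F=ZM^{-1}\dot MM^{-1}Z^*$, and therefore
$$\partial_s\mathcal K_v=\tau\big(M^{-1}Z'^*ZM^{-1}\dot MM^{-1}Z^*Z'\big)-\tau\big(M^{-1}\dot MM^{-1}Z'^*\tilde FZ'\big).$$
Each term contains the factor $\dot M$, so cyclicity of the trace applies. It shows that the right side equals $\tau(\dot M\,\partial\bar\partial M^{-1})$.

(2) Put $Y=e^sH^{-1}M^{-1}Z^*$. Differentiating (4.4) gives
$$\partial F_s=-\,Y\,Z'M^{-1/2}\,\big(e^sM^{-1/2}H^{-1}\big).$$
The last factor is a contraction, because $F_s\le1$. Moreover,
$$Y^*Y=ZM^{-1}(M-Z^*Z)M^{-1}Z^*=\tilde F(1-\tilde F)\le\tilde F.$$
Hence $\|\partial F_s\|_2^2\le\mathcal K_v$. The derivative of $F_s$ in $\operatorname{Re}\zeta$ is $\partial F_s+(\partial F_s)^*$. The claim follows from (4.1) and (1.1).

(3) Let $s=s_L$ and $f=H^{-1}g$. Using $4L^2H\le(H+L^2)^2$ and (4.3), we get
$$\|Z'g\|\le2\|\Pi f\|+2L\|f\|\le3L^{-1}\|(H+L^2)f\|\le CL^{-1}\langle g,Mg\rangle^{1/2}.$$
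Thus $\|Z'M^{-1/2}\|\le C/L$. Also $\tau(\tilde F)\le CL^2$, by Lemma 4.1 applied to $\bar w$. These two bounds give the claim. ∎

For $L\ge1$ and $s\le s_L$ we define the regularized log-determinant
$$G_s(y)=C_*|y|^2-\int_s^{s_L}N(\sigma,y)\,d\sigma,\qquad y\in B_L,$$
where $C_*$ is the constant in Lemma 4.2(3). By Lemma 4.2(1),
$$(v\cdot\nabla)^2G_s=2C_*+2\mathcal K_v(s,y)-2\mathcal K_v(s_L,y)\ge2\mathcal K_v(s,y).$$
Together with Lemma 4.2(2), this proves the following statement.

**Proposition 4.3.** *The function $G_s$ is smooth and convex on $B_L$, and $\mathcal E(F_s(iy))\le2\Delta G_s(y)$ there.*

### 4.3 Persistence of the zero modes

Let $P(y)$ be the orthogonal projection onto $\ker X(iy)$.

**Lemma 4.4.** *For every $y\in\mathbb R^2$ we have $\tau(P(y))=\nu(\{E\})$.*

*Proof.* As $s\to-\infty$, $N(s,y)$ decreases to $\tau(P(y))$. Hence $G_s(y)/|s|\to-\tau(P(y))$ on $B_L$. By Proposition 4.3, $y\mapsto\tau(P(y))$ is concave on every disc $B_L$. A non-negative concave function on $\mathbb R^2$ is constant. ∎

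We put
$$u(s,y)=N(s,y)-\nu(\{E\})=\tau\big(F_s(iy)-P(y)\big).$$
This function is non-negative and non-decreasing in $s$, and it tends to $0$ as $s\to-\infty$.

To obtain estimates that are uniform near an eigenvalue, we fix a second energy $E_0\in J$ and remove its atom. Set
$$\nu'=\nu-\nu(\{E_0\})\delta_{E_0},\qquad n(s)=\int\phi_s(\lambda-E)\,d\nu'(\lambda),\qquad\Phi(s)=\int_s^0n(\sigma)\,d\sigma\quad(s\le0).\tag{4.5}$$
When $E_0=E$, we have $n(s)=u(s,0)$.

**Proposition 4.5.** *There is $C_1$ with the following property. Let $s\le s'\le0$, $L^2\ge1+\Phi(s)$ and $0<\rho\le L/2$. Then*
$$\Big|\int_s^{s'}\big(u(\sigma,y)-u(\sigma,0)\big)\,d\sigma\Big|\le2C_1L|y|\qquad(|y|\le L/2),\tag{4.6}$$
$$\int_{B_\rho}\mathcal E(F_s(iy))\,dy\le C_1L\rho.\tag{4.7}$$

*Proof.* Let $P_0(y)$ be the projection defined as $P(y)$, but for the energy $E_0$. If $f$ is a unit vector in its range, then $\|X(iy)f\|=|E_0-E|$. The Cauchy–Schwarz inequality therefore gives $\langle f,F_\sigma(iy)f\rangle\ge\phi_\sigma(E_0-E)$. By Lemma 4.4 at the energy $E_0$,
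$$N(\sigma,y)\ge\nu(\{E_0\})\,\phi_\sigma(E_0-E)=N(\sigma,0)-n(\sigma).$$
For $\sigma\ge0$, Lemma 4.1 gives $n(\sigma)\le N(\sigma,0)\le Ce^\sigma$. Consequently, on $B_L$,
$$G_s(y)-G_s(0)\le C_*L^2+\Phi(s)+\int_0^{s_L}n(\sigma)\,d\sigma\le CL^2.$$

By convexity, $G_s(y)-G_s(0)\ge-(G_s(-y)-G_s(0))\ge-CL^2$. Hence $|\nabla G_s|\le CL$ on $B_{L/2}$. The same bound holds for $G_{s'}$, since $\Phi(s')\le\Phi(s)$.

Now (4.6) follows from $G_{s'}-G_s=\int_s^{s'}N\,d\sigma$. Inequality (4.7) follows from Proposition 4.3 and the divergence theorem. ∎

Suppose that $\Phi(-\infty)<\infty$ and $L^2=1+\Phi(-\infty)$. Then Proposition 4.5 applies to all $s\le0$. Put
$$\mathcal E_*(y)=\liminf_{k\to\infty}\mathcal E(F_{-k}(iy)).$$
We have $\|F_{-k}(iy)-P(y)\|_2^2\le u(-k,y)\to0$. Lower semicontinuity and Fatou's lemma give
$$\mathcal E(P(y))\le\mathcal E_*(y),\qquad\int_{B_\rho}\mathcal E_*(y)\,dy\le C_1L\rho\quad(\rho\le L/2).\tag{4.8}$$

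## 5 The logarithmic potential and the eigenvalues

In this section we take $E_0=E$. Then
$$\Phi(-\infty)=\frac12\int_{\lambda\ne E}\log\big(1+(\lambda-E)^{-2}\big)\,d\nu(\lambda).$$

**Proposition 5.1.** *For every $E\in J$ we have $\Phi(-\infty)=\int_{-\infty}^0u(\sigma,0)\,d\sigma<\infty$.*

*Proof.* Suppose that $\Phi(s)\to\infty$ as $s\to-\infty$. Since $u(s,0)\to0$, we have $\Phi(s)=o(|s|)$. Put $m=\nu(\{E\})$.

For $s$ so negative that $\Phi(s)\ge1$, choose $s_1<s$ with $\Phi(s_1)=2\Phi(s)$. Put
$$L^2=1+2\Phi(s),\qquad\rho=cL,\qquad c=\min\{1/2,\,1/(12C_1)\}.$$
Then $2C_1L\rho\le\Phi(s)/2$. By (4.7) there is $y=y(s)\in B_\rho$ such that $F:=F_s(iy)$ satisfies
$$\mathcal E(F)\le C_1/(\pi c).$$
By (4.6), at this point $y$,
$$\int_s^0u(\sigma,y)\,d\sigma\le\tfrac32\Phi(s),\qquad\int_{s_1}^su(\sigma,y)\,d\sigma\ge\tfrac12\Phi(s).\tag{5.1}$$
The first inequality and monotonicity give $u(s,y)\le\frac32\Phi(s)/|s|$. Hence $u(s,y(s))\to0$.

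*The operator $F$ has a spectral gap.* Since $0\le F-F^2\le F-P(y)$ and $F-F^2\le1$, we have
$$\|F-F^2\|_2^2\le u(s,y)\to0.$$
Also $\mathcal E(F-F^2)\le9\mathcal E(F)$ stays bounded. Lemma 3.4 shows that $\|F-F^2\|\to0$. So for large $|s|$ the spectrum of $F$ does not meet $[\frac14,\frac34]$.

*Only the kernel lies above this gap.* Let $Q=\mathbf 1_{[1/2,1]}(F)$. We have $\|F\|_2^2\le m+u(s,y)$, so Lemma 3.5 gives $\tau(Q)\in\mathcal D_K$ with $K$ independent of $s$. Moreover $P(y)\le Q\le P(y)+2(F-P(y))$, whence
$$m\le\tau(Q)\le m+2u(s,y).$$
Since $\mathcal D_K$ has no accumulation point, $\tau(Q)=m$ for large $|s|$. Thus $Q=P(y)$.

*Conclusion.* We have shown that $X(iy)^*X(iy)\ge e^{2s}$ on the orthogonal complement of the kernel. Consequently $u(\sigma,y)\le2e^{2(\sigma-s)}u(s,y)$ for $\sigma\le s$, and
$$\int_{-\infty}^su(\sigma,y)\,d\sigma\le u(s,y)\to0.$$
This contradicts the second inequality in (5.1). ∎

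**Proof of Theorem 2.3(1).** Let $E\in J$ be an eigenvalue with $m=\nu(\{E\})\le1$. By Proposition 5.1 we may use (4.8), and we take $\rho=L/2$. This gives a point $y$ with $\mathcal E(P(y))\le2C_1/\pi$.

By Lemma 4.4, $\|P(y)\|_2^2=\tau(P(y))=m\le1$. Lemma 3.5 then shows that $m\in\mathcal D_K$, where $K$ depends only on $\Gamma,\theta,J$. So $m$ is at least the smallest positive element of $\mathcal D_K$. Since $\nu(J)<\infty$, there are finitely many eigenvalues in $J$. ∎

## 6 The modulus of continuity

We now let $E_0\in J$ be arbitrary. We assume that either $E=E_0$ or $E\in J$ is not an eigenvalue. In both cases $n(s)\le u(s,0)$, so $\Phi(-\infty)<\infty$ by Proposition 5.1. Throughout this section,
$$L^2=1+\Phi(-\infty).$$
We fix $c_0\in(0,\frac12]$ such that $\frac{25}{16}C_0c_0\le\frac1{20}$, where $C_0$ is the constant in (3.2).

### 6.1 The halving estimate

**Lemma 6.1.** *There are $\mu_*\in(0,c_0]$ and $C_2$ with the following property. Let $0<\mu\le\mu_*$. Suppose that $\mu/2\le u(\sigma,0)\le\mu$ on a compact interval of length $\ell$ contained in $(-\infty,0]$. Then*
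$$\ell\le\frac{C_2L^2}{\mu\,q(c_0/\mu)}.$$

*Proof.* Put $q=q(c_0/\mu)$. Since $\mu q\le1$ and $L\ge1$, we may assume that $\ell\ge6$. Write the interval as $[s-2h,s+h]$ with $h=\ell/3\ge2$, and put
$$\rho=\min\Big\{\frac L2,\ \frac{h\mu}{8C_1L}\Big\}.$$

*Persistence.* Let $|y|\le\rho$. Monotonicity in $\sigma$ and (4.6) give
$$u(s,y)\le\frac1h\int_s^{s+h}u(\sigma,y)\,d\sigma\le\frac54\mu,\qquad u(s-h,y)\ge\frac1h\int_{s-2h}^{s-h}u(\sigma,y)\,d\sigma\ge\frac14\mu.$$

*A lower bound for the spread.* Put $S=F_s(iy)-P(y)\ge0$, so that $\tau(S)\le\frac54\mu$. Considering $x\le1$ and $x\ge1$ separately, one checks that
$$\frac1{1+e^{2h}x}\le\frac2{(1+x)^2}+\frac{2e^{-2h}}{1+x}\qquad(x>0).$$
Apply this to $e^{-2s}X(iy)^*X(iy)$ on the complement of its kernel, and take traces. We obtain
$$\tfrac14\mu\le u(s-h,y)\le2\|S\|_2^2+\tfrac52e^{-4}\mu,$$
and hence $\|S\|_2^2\ge\mu/10$.

Now use (3.2) with $r^2=c_0q/\mu$. This is allowed because $q\le c_0/\mu$. By the choice of $c_0$, the first term on the right of (3.2) is at most $\mu/20$. Therefore
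$$\mathcal E(S)\ge\frac{r^2\mu}{20}=\frac{c_0q}{20}\qquad\text{for every }y\in B_\rho.$$

*Comparison with the total curvature.* We have $\mathcal E(S)\le2\mathcal E(F_s(iy))+2\mathcal E_*(y)$. Integrating over $B_\rho$ and using (4.7) and (4.8), we get
$$\frac{c_0q}{20}\,\pi\rho^2\le4C_1L\rho,\qquad\text{that is,}\qquad q\rho\le CL.$$
Choose $\mu_*$ so small that $q(c_0/\mu_*)>2C$. Then $\rho=L/2$ is impossible. So $\rho=h\mu/(8C_1L)$, and $q\rho\le CL$ is the required bound. ∎

### 6.2 The iteration

Put $\mu_j=c_02^{-j}$, so that $q(c_0/\mu_j)=q(2^j)$. Using (2.2), fix $j_0$ such that
$$\mu_{j_0}\le\mu_*,\qquad C_2\sum_{i\ge j_0}\frac1{q(2^i)}\le\frac12.$$

**Proposition 6.2.** *There is $C_3$ with the following property. If $s_*\le0$ and $u(s_*,0)\le\mu_{j_0}$, then for every $j\ge0$,*
$$n(s)\le\mu_j\qquad\text{whenever }s\le s_*-C_3\big(1+\Phi(s_*)\big)\Lambda(j).$$

*Proof.* For $i\ge j_0$, the set $\{\sigma\le s_*:\mu_{i+1}<u(\sigma,0)\le\mu_i\}$ is an interval, possibly empty. By Lemma 6.1, its length $\ell_i$ satisfies
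$$\mu_i\ell_i\le\frac{C_2L^2}{q(2^i)}.\tag{6.1}$$
Since $n\le u(\cdot,0)$, we obtain
$$L^2=1+\Phi(-\infty)\le1+\Phi(s_*)+\sum_{i\ge j_0}\mu_i\ell_i\le1+\Phi(s_*)+\tfrac12L^2.$$
As $L$ is finite, this gives $L^2\le2(1+\Phi(s_*))$.

The set $\{\sigma\le s_*:u(\sigma,0)>\mu_j\}$ is either empty or an interval with right endpoint $s_*$. By (6.1), its length is
$$\sum_{j_0\le i<j}\ell_i\le C_2c_0^{-1}L^2\Lambda(j).$$
The proposition follows. ∎

### 6.3 End of the proof of Theorem 2.3

After enlarging $J$, it suffices by compactness to prove (2.3) for $E$ in a neighbourhood of a given interior point $E_0$ of $J$. Constants may now depend on $H$ and $E_0$. We write $n_E$ and $\Phi_E$ for the functions in (4.5), with $E_0$ fixed.

Since $\nu_c\le\nu'$ and $\phi_{\log\varepsilon}\ge\frac12$ on $[-\varepsilon,\varepsilon]$, we have
$$\nu_c([E-\varepsilon,E+\varepsilon])\le2n_E(\log\varepsilon).\tag{6.2}$$

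*The energy $E_0$.* For $E=E_0$, the assumption of Proposition 6.2 holds for some $s_*$. Since $\Lambda(j)\ge1$, we obtain
$$n_{E_0}(s)\le\mu_j\qquad\text{for }s\le-C\Lambda(j).\tag{6.3}$$

*Nearby energies.* Fix $\alpha\in(0,1)$ with $\nu(\{E_0\})\alpha^2\le\mu_{j_0}/2$. Let $d=|E-E_0|\in(0,d_0]$, where $d_0\le1$ is small. By Theorem 2.3(1), we may assume that $E$ is not an eigenvalue.

Put $s_*=\log(\alpha d)$. For $\sigma\ge s_*$ we have $d^2\le\alpha^{-2}e^{2\sigma}$, and therefore
$$\phi_\sigma(\lambda-E)\le(2+2\alpha^{-2})\,\phi_\sigma(\lambda-E_0)\qquad(\lambda\in\mathbb R).$$
It follows that $\Phi_E(s_*)\le(2+2\alpha^{-2})\Phi_{E_0}(-\infty)$, uniformly in $E$. It also follows that
$$u(s_*,0)\le\nu(\{E_0\})\alpha^2+(2+2\alpha^{-2})\,n_{E_0}(s_*)\le\mu_{j_0},$$
provided that $d_0$ is small enough. Proposition 6.2 now gives, with $C$ independent of $E$,
$$n_E(s)\le\mu_j\qquad\text{for }s\le\log(\alpha d)-C\Lambda(j).\tag{6.4}$$

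*Combining the two estimates.* Let $|E-E_0|=d\le d_0$ and $\varepsilon\le e^{-C'\Lambda(j)}$, with $C'$ large.

- If $d\ge\sqrt\varepsilon$, then $\log\varepsilon\le\log(\alpha d)-C\Lambda(j)$. We apply (6.2) and (6.4).
- If $d<\sqrt\varepsilon$, then $[E-\varepsilon,E+\varepsilon]\subset[E_0-2\sqrt\varepsilon,E_0+2\sqrt\varepsilon]$. We apply (6.2) at $E_0$, together with (6.3).

In both cases $\nu_c([E-\varepsilon,E+\varepsilon])\le2\mu_j\le2^{-j}$. This proves Theorem 2.3(2). ∎

## 7 The dimension of the spectrum and the time evolution

In this section the partial quotients of $\theta$ have bounded averages.

**Proof of Corollary 2.5(1).** The eigenvalues are locally finite. So the interior of $U$ contains a point of $\sigma(H)$ that is not an eigenvalue. Let $I\subset U$ be a small open interval around this point that contains no eigenvalue. Then $\nu_c(I)=\nu(I)>0$. Corollary 2.4(1) and the mass distribution principle give $\dim_H(\sigma(H)\cap I)\ge\gamma>0$. ∎

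**Proof of Corollary 2.5(2).** We follow the Guarneri–Combes–Last argument and use the following result [La, Theorem 3.2]. Suppose that the spectral measure of $\psi_1$ gives mass at most $C|I|^\gamma$ to every interval $I$ of length less than $1$. Then, for every trace class operator $B$ and every $T>0$,
$$\frac1T\int_0^T\big|\langle e^{-itH}\psi_1,Be^{-itH}\psi_1\rangle\big|\,dt\le C'\|B\|_1T^{-\gamma}.\tag{7.1}$$

Since $\tau$ is faithful, the spectral measure of $\psi$ is absolutely continuous with respect to $\nu$. By assumption, it is not carried by the eigenvalues. Hence there is a Borel set $\Sigma$, contained in a compact interval $J$, with three properties: it contains no eigenvalue, the Radon–Nikodym density is bounded on it, and $\psi_1=\mathbf 1_\Sigma(H)\psi\ne0$. By Corollary 2.4(1), estimate (7.1) applies to $\psi_1$.

Take $B=\mathbf 1_J(H)\chi_{B_R}\mathbf 1_J(H)$ with $R\ge1$. Its trace norm is at most $CR^2\nu(J)$. So the time average of $\|\chi_{B_R}e^{-itH}\psi_1\|^2$ is at most $CR^2T^{-\gamma}$. On the other hand,
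$$\|\psi_1\|^2=\langle e^{-itH}\psi_1,e^{-itH}\psi\rangle\le\|\psi\|\,\|\chi_{B_R}e^{-itH}\psi_1\|+\|\psi_1\|\,\|(1-\chi_{B_R})e^{-itH}\psi\|.$$
Take $R=cT^{\gamma/2}$ with $c$ small and $T$ large. Then the time average of $\|(1-\chi_{B_R})e^{-itH}\psi\|^2$ is at least $\|\psi_1\|^2/4$. Multiplying by $R^p$ proves the claim for large $T$. For the remaining $T\ge1$ we decrease the constant. ∎

**Example 7.1.** Let $b>0$, $A_{\rm per}=0$ and $H_\lambda=\Pi^2+\lambda V_0$, where $V_0$ is a non-constant real $\Gamma$-periodic trigonometric polynomial. *For all small $\lambda\ne0$, the part of $\sigma(H_\lambda)$ issuing from the lowest Landau level has positive Hausdorff dimension.*

To see this, let $P_\lambda$ be the spectral projection onto that part. Perturbation theory gives $\tau(P_\lambda)=\theta$, and $\lambda^{-1}(H_\lambda-b)P_\lambda\to P_0V_0P_0$ in norm as $\lambda\to0$.

Suppose that the claim fails along a sequence $\lambda\to0$. By Corollary 2.5(1), the corresponding parts of the spectrum consist of eigenvalues. The constant $\delta$ of Theorem 2.3(1), applied to $H_\lambda+2$, does not depend on $\lambda$. So there are at most $\theta/\delta$ of these eigenvalues. Thus $P_0V_0P_0$ has finite spectrum and satisfies a polynomial equation.

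However, $P_0e^{i\xi\cdot x}P_0=e^{-|\xi|^2/4b}\,\mathsf W_\xi$. Here the $\mathsf W_\xi$ are linearly independent Weyl unitaries on the range of $P_0$, and $\mathsf W_\xi\mathsf W_{\xi'}$ equals $\mathsf W_{\xi+\xi'}$ up to a phase. Let $\xi_*\ne0$ be a frequency of $V_0$ of maximal length. Then $\mathsf W_{k\xi_*}$ occurs in the $k$-th power of $P_0V_0P_0$ and in no lower power. This excludes a polynomial equation.

## Appendix A. Magnetic matrices and gap labelling

The map $\delta_\beta\otimes f\mapsto T_\beta f$ identifies $\ell^2(\Gamma)\otimes L^2(\Omega)$ with $L^2(\mathbb R^2)$. An operator $S\in\mathcal M$ then becomes the magnetic matrix
$$S=\sum_{\gamma\in\Gamma}W_\gamma\otimes S_\gamma,\qquad S_\gamma=\chi_\Omega T_\gamma^{-1}S\chi_\Omega,\qquad W_\gamma\delta_\beta=e^{-\frac{ib}2\gamma\wedge\beta}\delta_{\beta+\gamma}.$$
The $W_\gamma$ generate an irrational rotation algebra of angle $\pm\theta$. The trace $\tau$ is the tensor product of its canonical trace with the trace on $L^2(\Omega)$.

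For $\gamma=\gamma_1e_1+\gamma_2e_2$, define derivations by $d_iW_\gamma=2\pi i\gamma_iW_\gamma$. Since $\Omega$ is bounded,
$$\|S\|_2^2+\mathcal E(S)\ \asymp\ \sum_\gamma(1+|\gamma|^2)\|S_\gamma\|_{\rm HS}^2\ \asymp\ \|S\|_2^2+\|d_1S\|_2^2+\|d_2S\|_2^2.\tag{A.1}$$

We use the following classical theorem [PV, Ri, Co]. *If $e$ is an orthogonal projection in a finite matrix algebra over the smooth irrational rotation algebra, then $\tau(e)=p+n\theta$ with $p,n\in\mathbb Z$ and*
$$|n|=\frac1{2\pi}\big|\tau\big(e\,[d_1e,d_2e]\big)\big|.\tag{A.2}$$

**Proof of Lemma 3.5.** Let $\pi_R$ be finite rank projections on $L^2(\Omega)$ that increase to the identity. Put
$$F^{(R)}=\sum_{|\gamma|\le R}W_\gamma\otimes\pi_RF_\gamma\pi_R.$$
These operators are self-adjoint and converge to $F$ in the norm defined by (A.1). By Lemma 3.4 they converge in operator norm.

For large $R$, the circle $|z-1|=\frac12$ stays at distance at least $\frac18$ from the spectrum of $F^{(R)}$. The Riesz projection
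$$e=-\frac1{2\pi i}\oint_{|z-1|=1/2}(F^{(R)}-z)^{-1}\,dz$$
belongs to a finite matrix algebra over the smooth rotation algebra, which is stable under holomorphic functional calculus. For large $R$ it is at distance less than $1$ from $\mathbf 1_{[1/2,1]}(F)$. The two projections are then unitarily equivalent in $\mathcal M$, so they have the same trace.

Differentiating the resolvent gives
$$\|d_ie\|_2\le C\|d_iF^{(R)}\|_2\le C\|d_iF\|_2\le CK^{1/2}.$$
By (A.2), $\tau(e)=p+n\theta$ with $|n|\le CK$. ∎
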